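# The Sharp Stability Threshold of Random Lotka–Volterra Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

The Lotka–Volterra system with random interactions is a standard model of a large ecosystem. For interactions of strength $\sigma$ and correlation $\gamma$, statistical physics predicts a single stable equilibrium up to $\sigma_c=\sqrt2/(1+\gamma)$, and a loss of stability beyond it. To our knowledge, rigorous results have been confined to $\sigma<1/\sqrt{2(1+\gamma)}$, where the equilibrium problem is monotone.

We prove that $\sigma_c$ is the threshold for Gaussian interactions. (1) For every $\gamma\in(-1,1]$ and $\sigma<\sigma_c$, there is exactly one uninvadable equilibrium, unless the mean interaction is too cooperative. It is linearly stable and has the predicted truncated Gaussian abundances. (2) For $\gamma\le0$ and every $\sigma>\sigma_c$, all equilibria are unstable. For $0<\gamma<1$ the same holds on an explicit interval above $\sigma_c$. (3) For symmetric interactions with neutral or competitive mean, the equilibrium attracts every positive initial condition for all $\sigma<\sigma_c$.

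The difficulty is that the surviving species are selected by the matrix itself. We adapt an idea of Zhang and Li [ZL26] from linear programming: given a solution of a complementarity problem, the matrix is a conditioned Gaussian tilted by a determinant. Once the tilt is controlled, Gaussian comparison and transport inequalities can be applied to the selected matrix.

## 1 Introduction

### 1.1 The random Lotka–Volterra system

May [May72] asked when a large community with random interactions is stable, and answered the question for a linear model. In a nonlinear model some species go extinct, and the question concerns the community that remains. The standard setting is

$$
\frac{dN_i}{dt}=N_i\,r_i(N),\qquad r_i(N)=1-N_i-\frac\mu n\sum_{j=1}^nN_j+\sigma(AN)_i,\qquad N\in[0,\infty)^n. \tag{1.1}
$$

Here $\sigma>0$, $\mu\in\mathbb R$, and $A$ is a centered Gaussian *elliptic* matrix:

$$
\mathbb E[A_{ij}A_{kl}]=\frac{\delta_{ik}\delta_{jl}+\gamma\,\delta_{il}\delta_{jk}}n,\qquad -1<\gamma\le1 .
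$$

The entries are independent for $\gamma=0$ and symmetric for $\gamma=1$. Negative $\gamma$ favors predator–prey pairs.

An equilibrium is *uninvadable* if $r_i\le0$ for every absent species. We call it *stable* if the Jacobian of (1.1) has no eigenvalue with positive real part, and *strictly stable* if all eigenvalues have negative real part. Stable equilibria are uninvadable, because the growth rates of absent species are eigenvalues.

### 1.2 The predicted threshold and the selection barrier

The cavity and dynamical mean-field methods [DO89, OD92, Bun17, Gal18] predict a phase with a unique stable equilibrium, ending at

$$
\sigma_c=\frac{\sqrt2}{1+\gamma}.
$$

The rigorous theory starts from the criterion of Takeuchi and Adachi [TA80]. It applies when the symmetric part of $I-\sigma A$ is positive definite, that is, when $\sigma<1/\sqrt{2(1+\gamma)}$ [CEN22]. In that range the abundance law has been derived by approximate message passing [AHMN24, GHN25]. For independent interactions, this is half of the predicted phase. The survey [ABC+24] describes both approaches.

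Outside that range there is no monotonicity to give uniqueness. Stability then depends on the submatrix of survivors, which is not distributed as a fixed submatrix of $A$ [BJRG23].

Zhang and Li [ZL26] met a similar obstacle for linear programs iterated on one Gaussian matrix. They computed the law of the matrix given the optimal vertices and bounded its determinant factor. Talagrand's inequality then returned them to a Gaussian matrix. We carry this approach over to (1.1), where there may be exponentially many solutions to condition on, and obtain three results.

**1. The unique-equilibrium phase.** We prove existence, uniqueness, strict stability and the abundance law up to $\sigma_c$, for every $\gamma$ (Theorem 1.1).

**2. Sharpness.** On crossing $\sigma_c$, the system is left with no stable equilibrium, provided that $\gamma<1$ or $\mu\le0$ (Theorem 1.2).

**3. Global convergence.** For symmetric interactions and $\mu\ge0$, all positive trajectories converge throughout the predicted phase (Theorem 1.3).

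### 1.3 Main results

The parameters $\sigma,\gamma,\mu$ are fixed as $n\to\infty$. An event holds *with overwhelming probability* if it fails with probability at most $e^{-cn}$ for some $c>0$ and all large $n$.

Let $\xi\sim N(0,1)$ and $w_j(\Delta)=\mathbb E[(\Delta+\xi)^j\mathbf 1\{\Delta+\xi>0\}]$. The cavity equation is

$$
\sigma\,\bigl(w_2(\Delta)+\gamma w_0(\Delta)\bigr)=\sqrt{w_2(\Delta)}. \tag{1.2}
$$

For $\sigma<\sigma_c$ it has a unique positive root $\Delta$ (Lemma 3.1). At this root, set $\mu_c=-\sigma\Delta\sqrt{w_2}/w_1<0$.

**Theorem 1.1 (Below the threshold).** *Let $\sigma<\sigma_c$ and $\mu>\mu_c$. With overwhelming probability, (1.1) has exactly one uninvadable equilibrium $N^\star$, and $N^\star$ is strictly stable. In probability, the fraction of survivors tends to $w_0$, and the empirical law of $N^\star$ converges in $W_2$ to the law of*

$$
\frac{(\Delta+\xi)_+}{(\mu-\mu_c)\,w_1}.
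$$

*If instead $\mu<\mu_c$, then with overwhelming probability there is no uninvadable equilibrium.*

**Theorem 1.2 (Above the threshold).** *Let $\sigma>\sigma_c$, and assume that $2\gamma\sigma<\sqrt{1+\gamma}$ or that $\mu\le0$. With overwhelming probability, (1.1) has no stable equilibrium, and the initial conditions whose trajectories converge form a Lebesgue-null set.*

The first alternative always holds for $\gamma\le0$. For $0<\gamma\le1$, the inequality $8\gamma^2\le(1+\gamma)^3$ gives

$$
2\gamma\sigma_c\le\sqrt{1+\gamma},\qquad\text{strictly if }\gamma<1. \tag{1.3}
$$

Thus for every $\gamma<1$ and every $\mu$, Theorem 1.2 covers an interval starting at $\sigma_c$.

**Theorem 1.3 (Symmetric interactions).** *Let $\gamma=1$, $\mu\ge0$ and $\sigma<\sigma_c=1/\sqrt2$. With overwhelming probability, every trajectory starting in $(0,\infty)^n$ converges to $N^\star$.*

For $\gamma<1$ we prove local, but not global, attraction. We do not treat non-Gaussian entries, or the regime $\mu>0$, $2\gamma\sigma\ge\sqrt{1+\gamma}$, which contains the predicted glassy phase of the symmetric model [BBC18].

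### 1.4 Further related work

**Counting equilibria.** Ros, Roy, Biroli, Bunin and Turner [RRB+23] computed the exponential growth rate of the number of equilibria of (1.1) by Kac–Rice and replica methods, at a physics level of rigor. The exponent in Section 5 is a form of their annealed complexity. A vanishing exponent does not by itself give existence, uniqueness or stability. Equilibria of isotropic Gaussian vector fields are counted in [FK16, BFK21].

**Conditioning on critical points.** The use of a Kac–Rice bound to locate critical points, followed by Gaussian estimates at those points, appears in work on the TAP free energy [FMM21, CFM23].

**The community matrix.** It is commonly argued that multiplying the interaction matrix by the abundances does not change May's stability criterion [Sto18]. Sections 6 and 8 prove the versions of this statement that we need.

### 1.5 Organization and notation

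**Organization.** Section 2 outlines the proof and Section 3 collects the tools. Section 4 computes the conditional law of the matrix, and Section 5 locates the equilibria. Sections 6 and 7 prove Theorems 1.1 and 1.3. Section 8 proves Theorem 1.2, with one lemma deferred to Appendix A.

**Notation.** For a vector $u$, we write $|u|$ for the Euclidean norm, $\langle u\rangle=n^{-1}\sum_iu_i$, $\|u\|_n=|u|/\sqrt n$, and $\mathrm{emp}(u)$ for the empirical law. Products of vectors are coordinatewise, and $u\otimes v=uv^\top/n$. For matrices, $\|\cdot\|$ is the operator norm. The standard normal distribution function is $\Phi$. Constants $c,C>0$ do not depend on $n$. May's bound on the fraction of survivors is

$$
\phi_M=\frac1{\sigma^2(1+\gamma)^2}.
$$

Note that $\sigma<\sigma_c$ if and only if $\phi_M>1/2$.

## 2 Technical overview

**Conditioning on an equilibrium.** After rescaling, an uninvadable equilibrium solves $y=\eta\mathbf 1+\sigma Ay_+$. Given a solution, $A$ has a Gaussian law $Q$ tilted by the Jacobian of this equation. Conditioning $Q$ on an event of probability $e^{-O(n)}$ costs entropy $O(n)$. By transport, this moves the matrix by $O(1)$ in Frobenius norm, which leaves its limiting singular value distribution unchanged. We can therefore bound the tilt by a deterministic weight.

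**Locating the solutions.** Subtracting a multiple of $y_+$ from $y$ turns this weight into a product Gaussian density, times a factor of at most one. Below $\sigma_c$, this forces every solution to have the cavity law.

**Stability and uniqueness.** At such a solution, we compare the conditioned Gaussian matrix with its free model, which factorizes explicitly. This gives strict stability. It also makes the equation uniformly invertible on a ball of radius of order $\sqrt n$. Hence the number of solutions stays equal to one as $\sigma$ increases.

**Instability.** Above $\sigma_c$, the relevant solutions have a fraction of survivors larger than $\phi_M$. Since there may be exponentially many, we must show that each is stable with superexponentially small probability. Stability would make a characteristic polynomial abnormally small on a whole interval, and we show that this is sufficiently unlikely.

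## 3 Preliminaries

### 3.1 The cavity equation

Gaussian integration by parts gives $w_1=\Phi'(\Delta)+\Delta w_0$ and $w_2=w_0+\Delta w_1$. In particular, $w_0<w_2$ exactly when $\Delta>0$.

**Lemma 3.1.** *Equation (1.2) has a root $\Delta\ge0$ if and only if $\sigma\le\sigma_c$. This root is unique and continuous in $\sigma$, and it vanishes only at $\sigma_c$.*

*Proof.* Let $f=(w_2+\gamma w_0)/\sqrt{w_2}$. Then $f(0)=1/\sigma_c$ and $f(\infty)=\infty$. The identities above give

$$
w_2^{3/2}f'=w_1w_2-\gamma\Delta\,(w_0w_2-w_1^2).
$$

For $\Delta\ge0$ this is positive, since $0\le\Delta(w_0w_2-w_1^2)\le\Delta w_0w_2<w_1w_2$. ∎

### 3.2 The elliptic potential

Let $S$ be deterministic with $|S|/n\to\phi>0$. The counting measure of the singular values of $I-\sigma A_{SS}$, divided by $n$, converges in probability to a measure $\varpi_\phi$. The Brown measure of an elliptic element is uniform on the ellipse with semi-axes $1\pm\gamma$ [BL01], and is the semicircle law for $\gamma=1$. Hence

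$$
\Lambda(\phi):=\int\log s\;\varpi_\phi(ds)=\phi\,\bigl(V(t)-\log t\bigr),\qquad t=\frac1{\sigma\sqrt\phi},
$$

where $V$ is the logarithmic potential of that law:

$$
V(t)=\begin{cases}\gamma g^2/2-\log g,& t=g^{-1}+\gamma g,\quad 0<g\le1,\\[2pt] t^2/(2(1+\gamma))-1/2,& 0<t\le1+\gamma.\end{cases}
$$

We may write

$$
A=A^0+\sqrt{1-|\gamma|}\;\Gamma. \tag{3.1}
$$

Here $\Gamma$ has i.i.d. $N(0,1/n)$ entries. The matrix $A^0$ is independent of $\Gamma$ and equals $\sqrt{|\gamma|}$ times a symmetric ($\gamma>0$) or antisymmetric ($\gamma\le0$) Gaussian matrix. Let $\Lambda^0$ be the analogue of $\Lambda$ for $A^0$, and put

$$
\Lambda(\phi,\chi)=\phi\log(1-\gamma\chi)+\frac{\gamma\chi^2}{2\sigma^2}.
$$

**Lemma 3.2.**

1. *Let $\phi\le\phi_M$ and $\chi_\phi=\sigma\sqrt\phi\,g$. Then $\chi_\phi(1-\gamma\chi_\phi)=\sigma^2\phi$, $\gamma\chi_\phi\le\frac12$, and $\Lambda(\phi)=\Lambda(\phi,\chi_\phi)$. If $\gamma\ge0$, then $\Lambda(\phi)\le\Lambda(\phi,\chi)$ whenever $\gamma\chi\le\frac12$.*
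2. *If $\phi\ge\phi_M$, then $\Lambda(\phi)=\phi\log(\sigma\sqrt\phi)-\frac\phi2+\frac1{2\sigma^2(1+\gamma)}$.*
3. *If $\phi>\phi_M$ and $\gamma<1$, then $\Lambda^0(\phi)<\Lambda(\phi)$.*

*Proof.* The formulas follow by substitution, using $1-\gamma\chi_\phi=\sigma\sqrt\phi/g=1/(1+\gamma g^2)$. For $\gamma>0$, the derivative $\partial_\chi\Lambda$ has the sign of $\chi(1-\gamma\chi)-\sigma^2\phi$. This expression increases on $\{\gamma\chi\le\frac12\}$, so $\chi_\phi$ is the minimizer there.

For part 3, let $V^0$ be the potential for $A^0$. When $t^2\ge4\gamma$, its derivative is the smallest positive root $g$ of $g^{-1}+\gamma g=t$. Otherwise its derivative is $t/(2\gamma)$. Thus $V^0=V$ on $[1+\gamma,\infty)$. On $(0,1+\gamma)$ we have $(V^0)'>t/(1+\gamma)=V'$, so $V^0<V$. ∎

### 3.3 Three Gaussian inequalities

**Theorem 3.3 (Transport [Tal96]).** *If $Q$ is Gaussian with covariance at most $s^2I$, then $W_2^2(Q',Q)\le2s^2\,\mathrm{Ent}(Q'\mid Q)$ for every probability measure $Q'$.*

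**Theorem 3.4 (Comparison with the free model [BBH23]).** *Let $Y=Y_0+\sum_i\xi_iY_i$ be a Hermitian $d\times d$ matrix with i.i.d. standard Gaussian $\xi_i$. Let $Y_{\rm free}=Y_0\otimes1+\sum_iY_i\otimes s_i$ (tensor products), with free semicircular $s_i$. Set $\varsigma^2=\|\sum_{i\ge1} Y_i^2\|$, and let $\upsilon^2$ be the norm of the covariance matrix of the entries of $Y$. With probability at least $1-e^{-t^2}$, every eigenvalue of $Y$ is within*

$$
C\bigl(\sqrt{\varsigma\upsilon}\,(\log d)^{3/4}+\upsilon t\bigr)
$$

*of the spectrum of $Y_{\rm free}$, where $C$ is universal.*

**Theorem 3.5 (Small singular values [Sza91, Śni02, BGKS20]).** *Let $M$ be a deterministic real $k\times k$ matrix, and let $Z$ have i.i.d. $N(0,1)$ entries. The $i$-th smallest singular value of $M+Z$ is at most $ti/\sqrt k$ with probability at most $(Ct)^{i^2}$, where $C$ is universal.*

## 4 Conditioning on an equilibrium

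### 4.1 Rays

A *ray* is a pair $(y,\eta)\in\mathbb R^n\times\mathbb R$ such that

$$
y=\eta\mathbf 1+\sigma Ax,\qquad x=y_+,\qquad \|x\|_n=1. \tag{4.1}
$$

For any pair $(y,\eta)$ with $\|y_+\|_n=1$, let $S$ be the support of $x$, and write

$$
k=|S|,\qquad\phi=k/n,\qquad m=\langle x\rangle,\qquad a=\langle x(y-\eta\mathbf 1)\rangle=1-\eta m.
$$

Let $\hat x=x/\sqrt n$ and $P=I-\hat x\hat x^\top$. On $\mathbb R^S$, define

$$
X=\mathrm{diag}(x_S),\qquad B=I-\sigma A_{SS},\qquad J=-XB.
$$

At a ray, $Bx=\eta\mathbf 1$ and $Jx=-\eta x$. We call the ray *stable* if the other $k-1$ eigenvalues of $J$ have nonpositive real part.

**Lemma 4.1.** *The formula $N=x/(\eta+\mu m)$ is a bijection between rays with $\eta+\mu m>0$ and uninvadable equilibria. A stable equilibrium corresponds to a stable ray. If $y$ has no zero coordinate and all eigenvalues of $J$ have negative real part, then $N$ is strictly stable.*

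*Proof.* An uninvadable $N$ is nonzero, and the inverse map is

$$
y=\frac{N+r(N)}{\|N\|_n},\qquad \eta=\frac{1-\mu\langle N\rangle}{\|N\|_n}.
$$

The Jacobian of (1.1) is block triangular, with diagonal blocks $\|N\|_n\,\mathrm{diag}(y_{S^c})$ and $\|N\|_n(J-\mu\,x\otimes\mathbf 1)$. The second block maps $x$ to $-x$. On $\mathbb R^S/\mathrm{span}(x)$ it induces the same map as $\|N\|_nJ$. ∎

### 4.2 A priori bounds

Let $\Omega$ be the event that $\|A\|\le3$ and that $\sigma\|A_{TT}\|\le\frac12$ whenever $|T|\le\theta_0n$. If $0<2\gamma\sigma<\sqrt{1+\gamma}$, we also require

$$
\sigma\,u^\top Au\le\frac{1+\gamma}{2\gamma}\qquad\text{for all unit vectors }u\ge0. \tag{4.2}
$$

**Lemma 4.2.** *For small $\theta_0>0$, the event $\Omega$ has overwhelming probability. On $\Omega$, all rays lie in*

$$
\mathcal K=\{(y,\eta):\ \|y_+\|_n=1,\ \phi\ge1/C_0,\ |\eta|\le C_0,\ \|y\|_n\le C_0\}
$$

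*for a constant $C_0$.*

*Proof.* Splitting $A$ into symmetric and antisymmetric parts gives $\mathbb E\|A\|\le2\sqrt2+o(1)$ and $\mathbb E\|A_{TT}\|\le C\sqrt{|T|/n}$. As in [MR16], the Sudakov–Fernique inequality compares $u^\top Au$ with the linear process $\sqrt{2(1+\gamma)/n}\,\sum_i\xi_iu_i$. So its expected maximum over nonnegative unit vectors is at most $\sqrt{1+\gamma}$. Gaussian concentration and a union bound over $T$ prove the first claim.

At a ray, $\eta\mathbf 1\le x-\sigma Ax$ coordinatewise, so $\eta\le1+3\sigma$. If $k\le\theta_0n$, then $\eta m=\hat x^\top B\hat x\ge\frac12$, and hence $\sqrt\phi\ge m\ge1/(2+6\sigma)$. Thus $\phi$ is bounded below in all cases. Finally, $Bx=\eta\mathbf 1$ gives $|\eta|\sqrt\phi\le1+3\sigma$, and (4.1) bounds $\|y\|_n$. ∎

Let $\mathcal K'=\mathcal K$ if $\gamma\le0$, and $\mathcal K'=\mathcal K\cap\{2\gamma a\le1+\gamma\}$ if $\gamma>0$. At a ray, $a=\sigma\hat x^\top A\hat x$. We will use two facts.

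- If $2\gamma\sigma<\sqrt{1+\gamma}$, then on $\Omega$ every ray lies in $\mathcal K'$. By (1.3), this covers all $\sigma<\sigma_c$.
- Every point of $\mathcal K$ with $\eta\ge0$ lies in $\mathcal K'$, since then $a\le1$.

### 4.3 The selection density

Fix $(y,\eta)$ and put $v=(y-\eta\mathbf 1)/(\sigma\sqrt n)$. The vector $\sigma Ax$ has covariance $\sigma^2(I+\gamma\hat x\hat x^\top)$. Its density at $y-\eta\mathbf 1$ is

$$
p(y,\eta)=\frac{(2\pi\sigma^2)^{-n/2}}{\sqrt{1+\gamma}}\exp\Bigl(-\frac{|y-\eta\mathbf 1|^2}{2\sigma^2}+\frac{n\gamma a^2}{2\sigma^2(1+\gamma)}\Bigr). \tag{4.3}
$$

Let $Q=Q_{y,\eta}$ be the law of $A$ given $A\hat x=v$. By Gaussian regression, under $Q$ we have $A=\bar A+\tilde A$, where

$$
\bar A=v\hat x^\top+\gamma\,\hat x(Pv)^\top,\qquad \tilde A=PGP+\sqrt{1-\gamma^2}\;\hat x(P\zeta)^\top. \tag{4.4}
$$

Here $G$ is an unconditioned copy of $A$, and $\zeta\sim N(0,I/n)$ is independent of $G$.

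**Proposition 4.3 (Selection density).** *Almost surely no ray has a zero coordinate. For every measurable $\Psi\ge0$,*

$$
\mathbb E\sum_{\text{rays}}\Psi(y,\eta,A)=\int p(y,\eta)\;\mathbb E_Q[\mathcal J\,\Psi(y,\eta,A)],\qquad \mathcal J=\bigl|\det[\,BO,\ \mathbf 1_S\,]\bigr|.
$$

*The integral is against surface measure on $\{\|y_+\|_n=1\}$, and the columns of $O$ are an orthonormal basis of $x^\perp\subset\mathbb R^S$.*

*Proof.* Fix $S$. The pairs with $y_S>0$, $y_{S^c}<0$ and $|y_S|^2=n$ form an $n$-dimensional manifold. On it, $y-\eta\mathbf 1-\sigma Ay_+$ is a smooth $\mathbb R^n$-valued field, which is a submersion in $A$. By Sard's theorem, its zeros are almost surely nondegenerate. Setting a coordinate of $y_{S^c}$ to zero lowers the dimension, so there are almost surely no such zeros.

The differential in $(y,\eta)$ is block triangular, with the identity on $S^c$, and its absolute determinant is $\mathcal J$. The Kac–Rice (coarea) formula [AW09], summed over $S$, gives the identity. ∎

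Thus the law of the matrix given a ray is proportional to $\mathcal J\,dQ$. This is the counterpart of the selection density of [ZL26].

### 4.4 Removing the determinant

**Lemma 4.4 (Coupling).** *Fix $L$. Take points of $\mathcal K$ with $k/n\to\phi$, and events $\mathcal E_n$ with $Q(\mathcal E_n)\ge e^{-Ln}$. Then $A\sim Q(\cdot\mid\mathcal E_n)$ can be coupled with an unconditioned elliptic matrix $G$ so that $\mathbb E\|A-G\|_F^2=O(1)$. In particular, the singular value distribution of $B$ converges in probability to $\varpi_\phi$.*

*Proof.* The relative entropy with respect to $Q$ is at most $Ln$, and the covariance of $Q$ is at most $2I/n$. Theorem 3.3 gives a coupling with $Q$ at squared Frobenius cost $4L$. In (4.4), the difference $A-G$ has bounded rank and bounded expected squared norm. The last claim follows from the Hoffman–Wielandt inequality for singular values. ∎

Let $\mathfrak m$ be the measure on $\mathcal K$ with density $e^{n\Lambda(\phi)}p(y,\eta)$. Both this density and the volume of $\mathcal K$ are at most $e^{Cn}$.

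**Proposition 4.5 (Transfer).** *For any measurable family of events $\mathcal B(y,\eta)$,*

$$
\mathbb P\bigl(\Omega,\text{ and some ray has }A\in\mathcal B(y,\eta)\bigr)\le e^{o(n)}\int Q\bigl(\Omega\cap\mathcal B(y,\eta)\bigr)\,d\mathfrak m+e^{-n}.
$$

*Proof.* We claim that for all $\delta,L>0$ and large $n$,

$$
\sup_{\mathcal K}\ Q\bigl(\Omega,\ \mathcal J>e^{n(\Lambda(\phi)+\delta)}\bigr)\le e^{-Ln}. \tag{4.5}
$$

If not, apply Lemma 4.4 to these events along a subsequence. The Jacobian $\mathcal J$ is at most $\sqrt n$ times the product of the $k-1$ largest singular values of $B$. For every $\varepsilon>0$, therefore,

$$
\frac1n\log\mathcal J\le\int\log\max\{s,\varepsilon\}\,d\varpi_\phi+o_{\mathbb P}(1).
$$

For small $\varepsilon$ this contradicts the definition of the events.

On $\Omega$ we also have $\mathcal J\le e^{Cn}$. Insert both bounds in Proposition 4.3, with $L$ large and $\delta\to0$ slowly. ∎

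## 5 Locating the rays

### 5.1 Rays that obey May's bound

On $\mathcal K'$, define

$$
\chi=\begin{cases}a/(1+\gamma),&\gamma\ge0,\\ \chi_{\min\{\phi,\phi_M\}},&\gamma<0,\end{cases}\qquad\qquad h=y-\gamma\chi x.
$$

Then $\chi$ is bounded and $\gamma\chi\le\frac12$. The *defect* of a point is

$$
\mathfrak d=|a-(1+\gamma)\chi|+W_2\bigl(\mathrm{emp}(h),N(\eta,\sigma^2)\bigr).
$$

**Proposition 5.1.** *We have $\mathfrak m(\mathcal K'\cap\{\phi\le\phi_M\})\le n^C$. For fixed $\delta>0$, $\varepsilon\ge0$ and large $n$,*

$$
\mathfrak m\bigl(\mathcal K'\cap\{\phi\le\phi_M+\varepsilon,\ \mathfrak d\ge\delta\}\bigr)\le e^{(C\varepsilon-c\delta^2)n}.
$$

*For fixed $C_0$, these bounds are uniform over $\sigma$ in compact subsets of $(0,\infty)$.*

*Proof.* Lemma 3.2(1) and the local Lipschitz continuity of $\Lambda$ give $\Lambda(\phi)\le\Lambda(\phi,\chi)+C\varepsilon$. Next,

$$
|y-\eta\mathbf 1|^2=|h-\eta\mathbf 1|^2+n(2\gamma\chi a-\gamma^2\chi^2).
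$$

Substituting in (4.3) and completing the square gives

$$
e^{n\Lambda(\phi,\chi)}p=\frac{(1-\gamma\chi)^k}{\sqrt{1+\gamma}}\cdot\frac{e^{-|h-\eta\mathbf 1|^2/(2\sigma^2)}}{(2\pi\sigma^2)^{n/2}}\cdot\exp\Bigl(\frac{n\gamma\,(a-(1+\gamma)\chi)^2}{2\sigma^2(1+\gamma)}\Bigr). \tag{5.1}
$$

The last factor equals one for $\gamma\ge0$. For $\gamma<0$ it is at most $e^{-cn(a-(1+\gamma)\chi)^2}$.

Round $\chi$ down to a multiple of $1/n$. Also thicken the surface, by allowing $y_+$ to be multiplied by a factor in $[1,1+1/n]$. These operations change the integrand by a bounded factor and the defect by $O(1/n)$. They replace the surface integral by $O(n)$ volume integrals, each with a fixed $\chi$ and a prefactor $O(\sqrt n)$.

For fixed $\chi$, the map $y\mapsto h$ is a bijection of $\mathbb R^n$ with Jacobian $(1-\gamma\chi)^k$. So the first two factors of (5.1) become, up to a constant, the law $N(\eta\mathbf 1,\sigma^2I)$ of $h$. Under this law, the Wasserstein term in $\mathfrak d$ has mean $o(1)$ and is $n^{-1/2}$-Lipschitz in $h$. It therefore exceeds $\delta/3$ with probability at most $e^{-c\delta^2n}$. Integrating over $|\eta|\le C_0$ proves both bounds. ∎

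For $\sigma\le\sigma_c$, let $\Delta$ be the root in Lemma 3.1. Let $\nu_\sigma$ be the law of $(\Delta+\xi)_+/\sqrt{w_2}-\sigma(\Delta+\xi)_-$. A point is *$\varepsilon$-typical* if

$$
|\eta-\sigma\Delta|+W_2(\mathrm{emp}(y),\nu_\sigma)\le\varepsilon .
$$

**Lemma 5.2.** *Consider a sequence of points of $\mathcal K'$, at parameters $\sigma_n\to\sigma$, with $\mathfrak d\to0$ and $\phi\le\phi_M+o(1)$. Then $\sigma\le\sigma_c$, the points are $o(1)$-typical for $\sigma$, and $\phi\to w_0(\Delta)$. Moreover, $w_0<\phi_M$ if $\sigma<\sigma_c$, while $w_0=\frac12$ if $\sigma=\sigma_c$.*

*Proof.* Pass to a subsequence along which $\chi$ and $\eta$ converge, and write $\sigma\Delta$ for the limit of $\eta$. Since $x=h_+/(1-\gamma\chi)$, we have $\phi\to w_0(\Delta)$. The normalization of $x$ gives $1-\gamma\chi=\sigma\sqrt{w_2}$. Also,

$$
a=\langle x(h-\eta\mathbf 1)\rangle+\gamma\chi\longrightarrow\frac{\sigma^2w_0}{1-\gamma\chi}+\gamma\chi .
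$$

As $a-(1+\gamma)\chi\to0$, we obtain $\chi=\sigma w_0/\sqrt{w_2}$. These two equations give (1.2).

Let $\varrho=w_0/w_2$. Equation (1.2) gives $1+\gamma\varrho>0$ and

$$
1-\frac{w_0}{\phi_M}=\frac{(1-\varrho)(1-\gamma^2\varrho)}{(1+\gamma\varrho)^2}. \tag{5.2}
$$

We also have $\gamma\varrho=\gamma\chi/(1-\gamma\chi)\le1$. Suppose that $\Delta<0$, so that $\varrho>1$. Since $-1<\gamma\varrho\le1$, we get $\gamma^2\varrho<1$. Then (5.2) is negative, contrary to $w_0\le\phi_M$.

So $\Delta\ge0$, and Lemma 3.1 identifies it. If $\sigma<\sigma_c$, then $\varrho<1$ and (5.2) is positive. ∎

### 5.2 Rays that violate May's bound

**Proposition 5.3.** *If $\sigma<\sigma_c$, then $\mathfrak m(\phi\ge\phi_M)\le e^{-cn}$.*

*Proof.* Fix $k$ with $\phi\ge\phi_M>\frac12$. Use the coordinates $x$, $u=y_{S^c}/\sigma$ and $d=\eta/\sigma$. By (4.3) and Lemma 3.2(2), the density of $\mathfrak m$ is, up to a bounded factor,

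$$
(2\pi)^{-n/2}\phi^{k/2}\exp\Bigl(-\frac k2-\frac{|u-d\mathbf 1|^2}2+n\Bigl[dm\sqrt{\phi_M}-\frac{d^2\phi}2+\frac{\gamma d^2m^2}{2(1+\gamma)}\Bigr]\Bigr). \tag{5.3}
$$

The parameter $\sigma$ enters only through $\phi_M$.

*The case $d\ge0$.* Replace $\sigma$ by $\sigma'=1/((1+\gamma)\sqrt\phi)\in[\frac12,\sigma]$, keeping $(x,u,d)$ fixed. This replaces $\phi_M$ by $\phi$, so it can only increase (5.3). The new point lies in $\mathcal K'$ and satisfies May's bound for $\sigma'$ with equality. Since $\sigma'\le\sigma<\sigma_c$, Lemma 5.2 shows that its defect is bounded away from zero for large $n$. Proposition 5.1 at $\sigma'$ bounds the mass by $e^{-cn}$.

*The case $d<0$.* Since $m^2\le\phi$ and $\gamma\le1$, the last two terms in the bracket sum to at most $-d^2\phi/4$. Put $s=\sqrt{\phi_M/\phi}\le1$ and $x'=\sqrt\phi\,x$. Then $|x'|^2=k$ and $ndm\sqrt{\phi_M}=ds\sum_ix'_i$. Thicken the surface as before, and integrate over $x'>0$ and $u<0$. The mass is at most

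$$
n^C\sup_{d<0}\binom nk\,\Phi(|d|)^{n-k}\Bigl(e^{d^2s^2/2-d^2/4}\,\Phi(-s|d|)\Bigr)^k .
$$

Let $c_0=\sqrt{2/\pi}$. For $t\ge0$,

$$
2\Phi(t)\le e^{c_0t},\qquad 2\Phi(-t)\le e^{-c_0t-t^2/4}.
$$

The first inequality follows from log-concavity of $\Phi$. The second holds because the Gaussian hazard rate is convex [Sam53], with value $c_0$ and slope $2/\pi>\frac12$ at zero. The mass is therefore at most

$$
n^C\binom nk2^{-n}\ \sup_{d<0}\,e^{c_0|d|(n-k-sk)}.
$$

Now $s\phi\ge\phi_M>\frac12>1-\phi$, so the supremum is at most one. The binomial factor is at most $e^{-cn}$. Summing over $k$ finishes the proof. ∎

**Corollary 5.4.** *If $\sigma<\sigma_c$ and $\varepsilon>0$, then with overwhelming probability every ray is $\varepsilon$-typical. Moreover, $\mathfrak m(\mathcal K')\le n^C$.*

*Proof.* On $\Omega$ all rays lie in $\mathcal K'$. By Lemma 5.2, points of $\mathcal K'$ with $\phi\le\phi_M$ that are not $\varepsilon$-typical have defect bounded away from zero. Apply Propositions 5.1, 5.3 and 4.5. ∎

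## 6 The conditioned matrix at a typical ray

In this section $\sigma$ ranges over a compact subinterval of $(0,\sigma_c)$, and all constants are uniform on it. Given a point, consider two families of $n\times n$ diagonal matrices.

- **Family I** consists of $E_\lambda$ for $\mathrm{Re}\,\lambda\ge0$. Its entries are $x_i/(x_i+\lambda)$ on $S$, and zero off $S$.
- **Family II** consists of the matrices with entries in $[0,1]$ that agree with $E_0$ outside a set of at most $\theta n$ coordinates.

### 6.1 One diagonal matrix

**Lemma 6.1.** *There are $c,K>0$ such that the following holds for all sufficiently small $\varepsilon,\theta$ and large $n$. At every $\varepsilon$-typical point, and for every $E$ in either family,*

$$
Q\bigl(\|(I-\sigma AE)^{-1}\|>K\bigr)\le e^{-cn}.
$$

*Proof.* Let $\phi'n$ be the size of the support of $E$. Then $\phi'$ is close to $w_0$, and $w_0<\phi_M$ by (5.2). Let $g<1$ be the value associated with $\phi'$ in Section 3.2. On the support, $D_i=1/E_i$ has real part at least one.

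*Step 1: a scalar fixed point.* For $b\in\mathbb C$, let $R_0=E(I-bE)^{-1}$. We find $b$ such that

$$
b=\gamma\sigma^2\,\frac{\mathrm{tr}R_0}n,\qquad\kappa:=\sigma^2\,\frac{\mathrm{tr}R_0^*R_0}n\le g^2. \tag{6.1}
$$

If $\gamma\ge0$, the right side of the first equation maps the disc $|b|\le\gamma\chi_{\phi'}$ into itself. Brouwer's theorem gives a fixed point, and $\kappa\le\sigma^2\phi'/(1-\gamma\chi_{\phi'})^2=g^2$.

If $\gamma<0$, the same map preserves the half-disc $\{\mathrm{Re}\,b\le0,\ |b|\le\sigma^2\}$. At a fixed point, let $\beta=1-\mathrm{Re}\,b$. Taking real parts gives $\beta-1\ge|\gamma|\kappa\beta$, that is, $1/\beta\le1+\gamma\kappa$. Hence

$$
\kappa\le\sigma^2\phi'/\beta^2\le\sigma^2\phi'(1+\gamma\kappa)^2 .
$$

This says that $\kappa^{-1/2}+\gamma\kappa^{1/2}\ge g^{-1}+\gamma g$, so $\kappa\le g^2$.

*Step 2: the deterministic part.* We show that $T=I-(\sigma\bar A+bP)E$ has a bounded inverse.

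First let $E=E_\lambda$. By (4.4), the matrix $E^{-1}-\sigma\bar A-bP$ restricted to $\mathbb C^S$ is

$$
H=\lambda X^{-1}+(1-b)P+\eta\,\mathbf 1\otimes x+\gamma\eta\;x\otimes(\mathbf 1-mx).
$$

In particular, $Hx=(\lambda+\eta)\mathbf 1$. Suppose that $Hu=f$, and write $u=u'+\alpha x$ with $\langle u'\rangle=0$. Pairing with $\bar u'$ gives

$$
\lambda\bigl\langle|u'|^2/x\bigr\rangle+(1-b)\|Pu'\|_n^2-\gamma\eta m\,|\langle xu'\rangle|^2=\langle\bar u'f\rangle. \tag{6.2}
$$

The condition $\langle u'\rangle=0$ implies $m|\langle xu'\rangle|\le\sqrt\phi\,\|Pu'\|_n$. So the real part of the left side of (6.2) is at least

$$
\bigl(1-\mathrm{Re}\,b-\gamma_+\eta\phi/m\bigr)\|Pu'\|_n^2 .
$$

For $\gamma\le0$ the coefficient is at least one. For $\gamma>0$ and $\varepsilon,\theta\to0$, its lower limit is at least

$$
\sigma\sqrt{w_2}\,\bigl(1-\gamma\Delta w_0/w_1\bigr)>0 .
$$

Therefore $\|u'\|_n\le C\|f\|_n$.

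Next pair $Hu=f$ with $x$. The term $\lambda\langle u'\rangle$ vanishes, so $|\alpha|\,|\lambda+\eta|\,m\le C\|f\|_n$. Since $\eta$ and $m$ are bounded below, $\|H^{-1}\|\le C$. Extending $H^{-1}$ by zero, we have $T^{-1}=I+(\sigma\bar A+bP)H^{-1}$. This argument used only the region containing $b$, and not equation (6.1).

Now let $E$ belong to Family II. Write $\sigma\bar A+bP=bI+U_1U_2^\top$, where $U_1,U_2$ have two columns, each a bounded combination of $\hat x$ and $v$. By the Woodbury formula, $T^{-1}$ is bounded if and only if $(I_2-U_2^\top R_0U_1)^{-1}$ is bounded. We have just proved this for $E_0$, with the same $b$.

Changing $E$ on a set $F$ changes this $2\times2$ matrix by at most $C\sum_{i\in F}(\hat x_i^2+v_i^2)$. By typicality, this is uniformly small over $|F|\le\theta n$ when $\varepsilon$ and $\theta$ are small. So $T^{-1}$ is bounded here too.

*Step 3: the free model.* Let $R=ET^{-1}$. It is bounded and differs from $R_0$ by rank at most two. From (4.4) and (6.1),

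$$
\sigma^2\,\mathbb E[\tilde AR\tilde A]=bP+O(1/n),
$$

$$
\sigma^2\bigl\|\mathbb E[\tilde A^\top R^*R\tilde A]\bigr\|\le g^2+O(1/n),\qquad\sigma^2\bigl\|\mathbb E[\tilde ARR^*\tilde A^\top]\bigr\|\le g^2+O(1/n).
$$

Write $\tilde A=\sum_i\xi_iA_i$. Realize the semicircular variables as $s_i=l_i+l_i^*$ on the full Fock space, where $l_i^*l_j=\delta_{ij}$. Using tensor products, put

$$
\mathsf L=\sigma\sum_iA_i\otimes l_i,\qquad \mathsf L'=\sigma\sum_iA_i\otimes l_i^* .
$$

The three estimates say that $\mathsf L'R\mathsf L=bP+O(1/n)$, and that $\|R\mathsf L\|$ and $\|\mathsf L'R\|$ are at most $g+O(1/n)$. Multiplying out, in the manner of [Leh99],

$$
(I-\mathsf L'R)(I-\mathsf LR)\,T=I-(\sigma\bar A+\mathsf L+\mathsf L')E+O(1/n).
$$

All three factors on the left have bounded inverses. For the middle one, use $(I-\mathsf LR)^{-1}=I+\mathsf L(I-R\mathsf L)^{-1}R$. Thus the free model of $I-\sigma AE$ has a bounded inverse.

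Finally, apply Theorem 3.4 to the Hermitian dilation of $I-\sigma AE$. Here $\varsigma=O(1)$ and $\upsilon=O(n^{-1/2})$, and we take $t$ to be a small multiple of $\sqrt n$. ∎

### 6.2 All diagonal matrices

Write $F_\sigma(z)=z-\sigma Az_+$. A ray with $\eta>0$ is equivalent to a solution $z=y/\eta$ of $F_\sigma(z)=\mathbf 1$.

**Proposition 6.2.** *There are constants $\rho,K>0$ such that, for each $\sigma$ in the interval, the following holds with overwhelming probability. Every ray has $\eta>0$ and $\|z\|_n\le K$, and all eigenvalues of its matrix $J$ have negative real part. Moreover,*

$$
|F_\sigma(z')-F_\sigma(z'')|\ge|z'-z''|/K\qquad\text{whenever }\ \|z'-z\|_n\le\rho,\ \ \|z''-z\|_n\le\rho. \tag{6.3}
$$

*Proof.* Take nets of the two families in operator norm, with mesh $1/(6\sigma K)$.

Family I has a net of size $O(n)$. Indeed, each entry is 1-Lipschitz in $\log\lambda$, and is nearly $0$ or $1$ unless $|\lambda|$ is comparable to $x_i$. Family II has a net of size $\binom n{\lceil\theta n\rceil}C^{\theta n}$, which is at most $e^{cn/2}$ for small $\theta$.

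By Lemma 6.1 and a union bound, on $\Omega$ all the inverses have norm at most $2K$, except with $Q$-probability $e^{-cn/3}$. Corollary 5.4 and Proposition 4.5 transfer this statement to all rays.

For $\mathrm{Re}\,\lambda\ge0$,

$$
\det(\lambda-J)=\det(\lambda+X)\,\det(I-\sigma AE_\lambda)\ne0 .
$$

This proves the claim on the eigenvalues.

For (6.3), write $z'_+-z''_+=E(z'-z'')$, with diagonal entries in $[0,1]$. We can take $E=E_0$ except where $z'$ or $z''$ differs in sign from $z$. There are at most $\#\{i:|z_i|\le\sqrt\rho\}+2\rho n$ such coordinates. Since $\nu_\sigma$ has a bounded density, this number is at most $\theta n$ when $\rho$ and $\varepsilon$ are small. So $E$ is in Family II, and (6.3) follows after enlarging $K$. ∎

## 7 Closing the argument below the threshold

*Proof of Theorem 1.1.* Let $\sigma_0=\min\{\sigma,1/6\}$, and take $\rho,K$ from Proposition 6.2 for the interval $[\sigma_0,\sigma]$. Choose a finite grid from $\sigma_0$ to $\sigma$ with mesh

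$$
\tau\le\min\Bigl\{\frac1{6K},\ \frac\rho{30K^2}\Bigr\}.
$$

With overwhelming probability, $\|A\|\le3$ and Proposition 6.2 holds at every grid point. At $\sigma_0$, the map $z\mapsto\mathbf 1+\sigma_0Az_+$ is a contraction, so there is exactly one ray.

Let $\sigma',\sigma''$ be adjacent grid points, in either order, and suppose that $F_{\sigma'}(z)=\mathbf 1$. The difference $F_{\sigma''}-F_{\sigma'}$ is $3\tau$-Lipschitz. So $F_{\sigma''}$ satisfies (6.3) around $z$, with $2K$ in place of $K$.

By invariance of domain, $F_{\sigma''}$ maps the $\|\cdot\|_n$-ball of radius $\rho/4$ about $z$ onto a set containing the open ball of radius $\rho/(8K)$ about $F_{\sigma''}(z)$. The latter ball contains $\mathbf 1$, because

$$
\|F_{\sigma''}(z)-\mathbf 1\|_n\le3\tau K<\rho/(8K).
$$

Thus there is a solution at $\sigma''$ within distance $\rho/4$ of $z$. By (6.3), distinct solutions at $\sigma'$ are more than $\rho$ apart, so this assignment is injective.

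The number of rays is therefore the same at all grid points, and equals one. By Corollary 5.4, the unique ray at $\sigma$ is $\varepsilon$-typical with overwhelming probability, for each $\varepsilon>0$. In particular,

$$
\eta+\mu m\longrightarrow\sigma\Delta+\frac{\mu w_1}{\sqrt{w_2}}=\frac{(\mu-\mu_c)\,w_1}{\sqrt{w_2}}.
$$

All the assertions now follow from Lemma 4.1 and Propositions 4.3 and 6.2. ∎

*Proof of Theorem 1.3.* For symmetric $A$, the function

$$
\mathcal H(N)=\sum_iN_i-\frac{|N|^2}2-\frac\mu{2n}\Bigl(\sum_iN_i\Bigr)^2+\frac\sigma2N^\top AN
$$

satisfies $d\mathcal H/dt=\sum_iN_ir_i^2\ge0$ along trajectories. The proof of Lemma 4.2 gives $\sigma N^\top AN\le(1-c)|N|^2$ for all $N\ge0$, with overwhelming probability. So trajectories are bounded.

Almost surely every principal submatrix of $I-\sigma A+\mu\,\mathbf 1\otimes\mathbf 1$ is invertible, so there are finitely many equilibria. By LaSalle's principle, each trajectory converges to one of them. If the initial condition is positive, the limit is uninvadable, since a species with positive limiting growth rate cannot tend to zero. By Theorem 1.1, the limit is $N^\star$. ∎

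## 8 Instability above the threshold

### 8.1 May's bound for the community matrix

Call a point *spread* if

$$
\#\{i\in S:\ x_i\le e^{-C_1j}\}\le n/j\qquad\text{for all }1\le j\le n .
$$

The points of $\mathcal K$ that fail this condition for a given $j$ have volume at most $e^{Cn}(e^{-C_1j})^{n/j}$. We fix $C_1$ so large that the non-spread points have $\mathfrak m$-mass at most $e^{-n}$.

**Proposition 8.1.** *Fix $\varepsilon,L>0$. For large $n$, every spread point of $\mathcal K$ with $\phi\ge\phi_M+\varepsilon$ satisfies*

$$
Q(\Omega,\text{ the ray is stable})\le e^{-Ln}.
$$

In this section we regard $E_\lambda$ as a matrix on $\mathbb R^S$. We need the following lemma, which is proved in Appendix A.

**Lemma 8.2.** *Let $\gamma<1$ and $\delta,L>0$. There are an integer $\ell$ and an arbitrarily small $\theta>0$ with the following property. Take points of $\mathcal K$ with $\eta\to\eta_\infty$, and distinct positive numbers $\lambda_1,\dots,\lambda_\ell$, all different from $-\eta_\infty$. For large $n$, outside an event of $Q$-probability $e^{-Ln}$, the following holds on $\Omega$. For some $j$, the product of the $\lfloor\theta n\rfloor$ smallest singular values of $I-\sigma E_{\lambda_j}A_{SS}$ is at least $e^{-\delta n}$.*

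*Proof of Proposition 8.1.* Suppose that the bound fails along a sequence. Condition $Q$ on the event in question, and couple $A$ with $G$ by Lemma 4.4. We may assume that $\phi$ and $\eta$ converge, and that $n^{-1}\sum_{i\in S}\delta_{x_i}\to\pi$. Since the points are spread, $\pi$ has no atom at zero.

If $\gamma=1$, then $J$ is similar to $-X^{1/2}BX^{1/2}$. Stability then allows $B$ at most one negative eigenvalue. But $2\sigma\sqrt\phi>1$, so the semicircle law and the coupling give a positive fraction of negative eigenvalues. This is a contradiction.

Now assume $\gamma<1$. Let $A^0$ be an unconditioned copy of the matrix in (3.1), and let $J^0=-X(I-\sigma A^0_{SS})$. With overwhelming probability, $A^0$ also satisfies the two norm bounds defining $\Omega$. Passing to a subsequence, we fix realizations along which the countably many convergences in probability used below all hold.

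The squared Frobenius norms of $J$ and $J^0$ are $O(n)$. So their eigenvalue counting measures, divided by $n$, have bounded second moments. We may assume that they converge to measures $\nu$ and $\nu^0$. For $\lambda>0$, define

$$
U(\lambda)=\int\log|\lambda-z|\,\nu(dz)-\int\log(\lambda+x)\,\pi(dx),
$$

and define $U^0$ from $\nu^0$ in the same way. By stability, $\nu$ is supported in the closed left half-plane, and

$$
\frac1n\log|\det(I-\sigma E_\lambda A_{SS})|\longrightarrow U(\lambda)\qquad(\lambda>0,\ \lambda\ne-\eta_\infty). \tag{8.1}
$$

The analogous convergence for $A^0$ holds after averaging over any compact interval of positive $\lambda$.

*Step 1: $U=U^0$ on $(0,\infty)$.* At most $\theta_0n$ coordinates of $x$ exceed $\theta_0^{-1/2}$. On the other coordinates, $E_\lambda\le\theta_0^{-1/2}/\lambda$. Hence there is a constant $\lambda_*$ such that

$$
\bigl\|\sigma E_\lambda^{1/2}A_{SS}E_\lambda^{1/2}\bigr\|\le\tfrac34\qquad(\lambda\ge\lambda_*),
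$$

and likewise for $A^0$. For these $\lambda$, the left side of (8.1) is the uniformly convergent series

$$
-\sum_{j\ge1}\frac{\sigma^j}{jn}\,\mathrm{tr}(E_\lambda A_{SS})^j .
$$

By the coupling, we may replace $A$ by $G$ in each term. By Wick's formula, the normalized trace is asymptotically a sum over noncrossing pairings, with weight $\gamma$ for each pair. The same sum arises for $A^0$. Thus $U=U^0$ on $(\lambda_*,\infty)$.

Both measures are invariant under conjugation. Differentiating, we find that their Stieltjes transforms agree on $(\lambda_*,\infty)$.

If $\gamma\le0$, the spectrum of $J^0$ lies in the left half-plane, because the symmetric part of $X^{1/2}(I-\sigma A^0_{SS})X^{1/2}$ is $X$.

If $\gamma>0$, the spectrum of $J^0$ is real and at most $\lambda_*$. The two transforms then agree on $\{\mathrm{Re}\,\lambda>0\}\setminus(0,\lambda_*]$. The transform of $\nu$ is analytic across this segment, so Stieltjes inversion gives $\nu^0((0,\infty))=0$.

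In both cases, $U$ and $U^0$ are real analytic on $(0,\infty)$, and hence equal.

*Step 2: comparison near zero.* Let $\delta=(\Lambda(\phi)-\Lambda^0(\phi))/5$, which is positive by Lemma 3.2(3). Since $\pi$ has no atom at zero,

$$
\lim_{\lambda\downarrow0}\ \limsup_n\ \frac1n\|I-E_\lambda\|_F^2=0 .
$$

So, by the Hoffman–Wielandt inequality, inserting $E_\lambda$ changes the singular value distributions by an arbitrarily small amount in $W_2$ when $\lambda$ is small. For $A^0$, truncating the logarithm from below then gives

$$
U^0(\lambda)\le\Lambda^0(\phi)+\delta\qquad\text{for all small }\lambda. \tag{8.2}
$$

Take $\theta,\ell$ from Lemma 8.2, with $L+1$ in place of $L$ and with $\theta\log(1+3\sigma)\le\delta$. Sum the logarithms of all but the $\lfloor\theta n\rfloor$ smallest singular values of $B$, and divide by $n$. By Lemma 4.4, the limit is at least $\Lambda(\phi)-\delta$. Since $\varpi_\phi$ has no atom at zero, the same sum for $I-\sigma E_\lambda A_{SS}$ has lower limit at least $\Lambda(\phi)-2\delta$ for all small $\lambda$.

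Choose $\lambda_1,\dots,\lambda_\ell$ this small. The exceptional event of Lemma 8.2 has conditional probability at most $e^{-n}$, so our realizations may be taken outside it. By (8.1), some $j$ satisfies

$$
U(\lambda_j)\ge\Lambda(\phi)-3\delta>\Lambda^0(\phi)+\delta .
$$

This contradicts Step 1 and (8.2). ∎

### 8.2 Proof of Theorem 1.2

By Lemma 4.1, a stable equilibrium gives a stable ray. On $\Omega$ this ray lies in $\mathcal K'$. Under the first hypothesis, this follows from (4.2). Under the second, it follows from $\eta>-\mu m\ge0$.

Since $\sigma>\sigma_c$, Lemma 5.2 gives $\delta>0$ such that, for large $n$, every point of $\mathcal K'$ with $\phi\le\phi_M+\delta$ has defect at least $\delta$. By Proposition 5.1, for a sufficiently small $\varepsilon\in(0,\delta)$,

$$
\mathfrak m\bigl(\mathcal K'\cap\{\phi\le\phi_M+\varepsilon\}\bigr)\le e^{-cn}.
$$

The non-spread points have mass at most $e^{-n}$. The remaining points have mass at most $e^{Cn}$, and we apply Proposition 8.1 to them with $L=C+1$. Proposition 4.5 now shows that, with overwhelming probability, there is no stable equilibrium.

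As in Section 7, there are almost surely finitely many equilibria. Each has an eigenvalue with positive real part. By the center-stable manifold theorem, a trajectory converging to it eventually lies in a local manifold of dimension less than $n$. The preimages of these manifolds under the integer-time flow maps form a null set. ∎

## AI disclosure

This paper was written by Claude, an AI system. The proofs have not been checked by a human referee or a proof assistant.

## Appendix A. Deferred proof of Lemma 8.2

Let $M_j=\lambda_jX^{-1}+B$. In (3.1), conditioning on $A\hat x$ does not affect $\Gamma P$. So under $Q$, the matrix $M_j$ is the sum of $-\sigma\sqrt{1-|\gamma|}\,\Gamma_{SS}P$ and an independent matrix.

We have $M_jx=(\lambda_j+\eta)\mathbf 1$, and the compression of $M_j$ from $x^\perp$ to $\mathbf 1^\perp$ has a density. Hence $M_j$ is almost surely invertible. Moreover,

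$$
(I-\sigma E_{\lambda_j}A_{SS})^{-1}=I+\sigma M_j^{-1}A_{SS}.
$$

Write $s_{(i)}$ for the $i$-th smallest singular value. On $\Omega$, it follows that

$$
s_{(i)}(I-\sigma E_{\lambda_j}A_{SS})\ge c\min\{1,s_{(i)}(M_j)\}. \tag{A.1}
$$

**Intermediate singular values.** Apply Theorem 3.5 to the compression of $M_j$ to $x^\perp$, and use interlacing. For each $j$ and $2\le i\le k$, except with probability $e^{-(L+1)n}$,

$$
s_{(i)}(M_j)\ge\frac{ci}n\exp\Bigl(-\frac{4(L+1)n}{i^2}\Bigr).
$$

The product of the right sides of (A.1) over $i_0<i\le\theta n$ is then at least

$$
\exp\Bigl(-n\theta\log\frac C\theta-\frac{4(L+1)n}{i_0}\Bigr).
$$

This exceeds $e^{-\delta n/2}$ when $\theta$ is small and $i_0$ is a large constant.

**The smallest singular values.** Let $\delta'=\delta/(3i_0)$. Let $\mathcal E$ be the event that $\Omega$ holds and $\|M_j^{-1}\|>e^{\delta'n}$ for every $j\le\ell$. On $\Omega\setminus\mathcal E$, for some $j$, the first $i_0$ factors have product at least $e^{-\delta n/2}$. It remains to bound $Q(\mathcal E)$.

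Draw an independent uniform unit vector $e\in\mathbb R^S$. Let $v_j$ be a unit vector spanning the kernel of $(I-ee^\top)M_j$, chosen as a function of that matrix. Then $v_j$ is parallel to $M_j^{-1}e$. On $\mathcal E$, with probability at least $\frac12$ over $e$,

$$
|e^\top M_jv_j|=|M_jv_j|\le t:=ne^{-\delta'n}\qquad\text{for all }j\le\ell. \tag{A.2}
$$

Since $\lambda_j-J=XM_j$ and $\|X\|\le\sqrt n$, this gives $|(\lambda_j-J)v_j|\le\sqrt n\,t$. Adjoin $v_0=\hat x$, which is an exact eigenvector of $J$ with eigenvalue $\lambda_0=-\eta$. The numbers $\lambda_0,\dots,\lambda_\ell$ are separated by a constant, and $\|J\|\le C\sqrt n$.

Apply $\prod_{i\ne j}(J-\lambda_i)$ to a combination $\sum_i\alpha_iv_i$. This gives

$$
|\alpha_j|\le n^C\Bigl(\Bigl|\sum_i\alpha_iv_i\Bigr|+t\,|\alpha|\Bigr),
$$

where $C$ may now depend on $\ell$. Since $t$ is exponentially small, the matrix $[v_0,\dots,v_\ell]$ has smallest singular value at least $n^{-C}$. The same is then true of $[Pv_1,\dots,Pv_\ell]$.

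This last property does not depend on the Gaussian row $e^\top\Gamma_{SS}P$. Condition on everything except that row. When the property holds, the vector $(e^\top M_jv_j)_{j\le\ell}$ is Gaussian with covariance at least $n^{-C}I$. So (A.2) has conditional probability at most $n^Ct^\ell$, and

$$
Q(\mathcal E)\le n^Ce^{-\ell\delta'n}.
$$

Choose $\ell\ge(L+1)/\delta'$. A union bound over the $O(n)$ exceptional events completes the proof. ∎
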